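\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\uphi}{\underline{\varphi}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\av}{av}

\begin{document}

\centerline{\bf\Large The K\"ahler-Ricci flow is continuous}
\smallskip
\centerline{\bf\Large through divisorial contractions and flips}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract} \
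We prove that the K\"ahler-Ricci flow with surgeries of Song and Tian is a continuous path in the Gromov-Hausdorff topology. This holds in all dimensions, on both sides of every divisorial contraction and flip, for varieties with arbitrary klt singularities, and up to the final collapse onto the base of a Fano fibration. Every time slice is homeomorphic to the underlying variety, and every non-collapsed slice is the metric completion of its smooth part. The theorem of Song and Weinkove on contractions to orbifold points is a special case.

\section{Introduction}

If the canonical bundle of a compact K\"ahler manifold is not nef, the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega|_{t=0}=\omega_0,
\end{equation}
becomes singular in finite time \cite{TZ}. Song and Tian \cite{ST} proposed that its singularities carry out the minimal model program. They continued the flow through divisorial contractions and flips as a family of currents with bounded potentials, and conjectured \cite[Section 6.2]{ST} that these surgeries are also metric ones. The time slices should be compact metric spaces, homeomorphic to the varieties on which they live, and they should vary continuously in the Gromov-Hausdorff topology.

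Song and Weinkove established this picture for the blow-down of exceptional divisors to smooth points \cite{SW1}, and then for disjoint divisors $\mathbb P^{n-1}$ with normal bundles $\mathcal O(-k)$ contracted to orbifold points \cite[Theorem 1.1]{SW2}. The latter theorem has two halves. As $t$ increases to the singular time, the flow converges to the completion of the limiting smooth metric, and this completion is homeomorphic to the contracted space. As $t$ decreases to the singular time, the continued flow converges to the same space. For other special contractions and flips see \cite{SY,So,G,CHL}.

The first half is now known for every first singularity on a smooth manifold. Li and Zhang \cite{LZ1} proved that a non-collapsed flow has a unique Gromov-Hausdorff limit (see also \cite{ZZ}). Jian and Song \cite{JS2} used their Type I bound for the scalar curvature \cite{JS1} to prove convergence to a space homeomorphic to the contraction, whether or not the volume collapses. Li and Zhang \cite[Theorem A.1]{LZ2} identified the non-collapsed limit with the metric completion. These theorems rest on the theory of smooth Ricci flows, whereas after one surgery the flow usually lives on a singular variety. As far as we know, the second half has been proved only for special surgeries, and neither half for flows on general klt varieties.

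Here we prove both halves at every singular time. To state the result we need some terminology. K\"ahler forms on a complex space are defined by local embeddings, classes are taken modulo $\ddbar$ of smooth functions, and $c_1$ is normalized so that $-\Ric$ represents $c_1(K)$. A \emph{surgery sequence} consists of times $0=T_0<T_1<\dots<T_N=T<\infty$ and holomorphic maps between connected normal compact K\"ahler spaces
\[
Y_0\xleftarrow{\ \pi_0^+=\mathrm{id}\ }X_1\xrightarrow{\ \pi_1\ }Y_1\xleftarrow{\ \pi_1^+\ }X_2\xrightarrow{\ \pi_2\ }\cdots\xleftarrow{\ \pi_{N-1}^+\ }X_N\xrightarrow{\ \pi_N\ }Y_N
\]
with the following properties.
\begin{enumerate}
\item[(a)] Each $X_i$ has dimension $n\ge2$ and klt singularities. The map $\pi_N$ is surjective with connected fibers, and the other maps are bimeromorphic.
\item[(b)] There are K\"ahler forms $\omega_{Y_i}$ on $Y_i$, with $\omega_{Y_0}=\omega_0$, such that the class
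\[
[(\pi_{i-1}^+)^*\omega_{Y_{i-1}}]+(t-T_{i-1})\,c_1(K_{X_i})
\]
is K\"ahler for $T_{i-1}<t<T_i$ and equals $[\pi_i^*\omega_{Y_i}]$ for $t=T_i$.
\end{enumerate}
Condition (b) is the cohomological hypothesis of \cite{SW2}, imposed at each step. For a divisorial contraction $\pi_i^+$ is the identity, and for a flip $\pi_i$ and $\pi_i^+$ are small. We assume nothing about the exceptional sets, and the contractions need not be extremal.

Put $Z_t=X_i$ for $T_{i-1}<t<T_i$ and $Z_{T_i}=Y_i$. Let $I$ be the set of $t\in(0,T]$ with $\dim Z_t=n$, so that $I$ is $(0,T]$ or $(0,T)$. Fix a compact K\"ahler manifold $W$ which is a common resolution of the $X_i$, and a Zariski open set $M\subset W$ which is mapped isomorphically onto an open subset of each $Z_t$, $t\in I$. We arrange that $W\setminus M$ is a divisor with simple normal crossings. The \emph{K\"ahler-Ricci flow along the surgery sequence} is the unique solution $\omega(t)$ with bounded potentials, as in \cite{ST,BG}; it is constructed in Section \ref{secflow}.

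\begin{theorem}\label{main}
Let $\omega(t)$ be the K\"ahler-Ricci flow along any surgery sequence. Then:
\begin{enumerate}
\item[(i)] $\omega(t)$ is a smooth solution of \eqref{krf} on $M\times I$, including at the times $T_i\in I$.
\item[(ii)] For each $t\in I$, the distance function $d_t$ of $(M,\omega(t))$ extends to a metric on $Z_t$ which induces the analytic topology. Thus $(Z_t,d_t)$ is the metric completion of $(M,\omega(t))$.
\item[(iii)] If $\dim Y_N<n$, then as $t\to T^-$ the functions $d_t$ converge uniformly on $X_N\times X_N$ to the pull-back of a metric $d_T$ on $Y_N$ which induces the analytic topology.
\item[(iv)] The pull-back of $d_t$ is a continuous function on $W\times W\times(0,T]$. Consequently $t\mapsto(Z_t,d_t)$ is continuous on $(0,T]$ in the Gromov-Hausdorff topology. In particular, for $0<i<N$,
\[
\lim_{t\to T_i^-}(X_i,d_t)=(Y_i,d_{T_i})=\lim_{t\to T_i^+}(X_{i+1},d_t).
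\]
\end{enumerate}
\end{theorem}

Deleting a proper analytic subset from a K\"ahler manifold does not change distances. So in (ii) one may replace $M$ by any Zariski open subset of the regular locus of $Z_t$ on which $\omega(t)$ is a smooth K\"ahler metric. The situation of \cite[Theorem 1.1]{SW2} is the case where $N=2$, $X_1$ is smooth, and $Y_1=X_2=Y_2$ is the orbifold.

In the projective case the surgeries exist by \cite{BCHM}, and no hypothesis remains.

\begin{corollary}\label{proj}
Let $X$ be a projective manifold of dimension $n\ge2$, $H$ an ample $\mathbb Q$-divisor and $\omega_0\in c_1(H)$ a K\"ahler metric. The K\"ahler-Ricci flow with surgeries starting at $\omega_0$ is a Gromov-Hausdorff continuous path of compact metric spaces, defined for all $t\ge0$ such that $H+tK_X$ is pseudo-effective. Its slice at time $t$ is homeomorphic to the ample model of $H+tK_X$.
\end{corollary}

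We do not prove that the collapsed limit in (iii) comes from a smooth metric on an open set, and we do not consider the limit $t\to\infty$.

The proof uses neither a Type I bound nor a compactness theory for Ricci flows. In Section \ref{secgrad} we prove the gradient estimate for the heat equation along the singular flow, and show that its solutions are continuous on the varieties. For this we view the heat equation as the linearization of the Monge-Amp\`ere flow, and bound the second variation by means of Rubinstein's Ricci iteration \cite{R}. The static counterpart of the gradient estimate is contained in the RCD theorem of Guo, Song and Sturm \cite{GSS}. Approximation by metrics whose Ricci curvature has small error in an integral sense is used in \cite{C+}, and Lemma \ref{schwarz} is a parabolic version of the strict positivity proved there.

Sections \ref{secheat} and \ref{seccomp} show that heat kernels concentrate near their base points, and deduce (ii) and continuity from the right. The main tool is a variant of the weighted Ricci potential of \cite{JST}. Continuity from the left is proved in Section \ref{secleft}. Like the argument of \cite{LZ2} for smooth manifolds, it splits off a complex line along a minimizing path and controls lengths by a potential. We replace their blow-up limits and curvature bound by a heat equation with drift. The last two sections treat the collapsing time and Corollary \ref{proj}.

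\section{The flow on a common resolution}\label{secflow}

In this section we write the whole flow as one Monge-Amp\`ere flow on $W$ and prove part (i) of Theorem \ref{main}. The techniques are mostly those of \cite{ST,BG}, but we need them across the surgery times.

Any $t\in(0,T)$ is the final time of a shorter surgery sequence ending with $Z_t$: choose a K\"ahler form $\omega_{Z_t}$ in the class at time $t$. This \emph{truncation} changes the reference data below by smooth terms and does not change the metrics. We may therefore assume, until Section \ref{seccollapse}, that $\pi_N$ is bimeromorphic.

We write $\Delta=\tr_\omega\ddbar$, $\Box=\partial_t-\Delta$ and $R=\tr_\omega\Ric$. For real $f$ put $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$, and scale the Riemannian metric so that this is the squared norm of $df$. The full covariant derivative of $\partial w$ has norm $|\nabla\partial w|^2=|w_{ij}|^2+|w_{i\bar j}|^2$. Along \eqref{krf} we have
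\begin{gather}
\Box\langle\partial w,\partial w'\rangle=-\langle\nabla\partial w,\nabla\partial w'\rangle+\langle\partial\Box w,\partial w'\rangle+\langle\partial w,\partial\Box w'\rangle,\label{bochner}\\
\Box R=|\Ric|^2,\qquad \Box\Delta w=\langle\Ric,\ddbar w\rangle+\Delta\Box w.\label{evol}
\end{gather}

Fix a K\"ahler form $\omega_W$. For each component $E$ of $W\setminus M$ let $l_E\le-1$ be the logarithm of the squared norm of a defining section, and put $l=\sum l_E$. Let $\theta_t$ be the piecewise affine path of forms on $W$ which equals the pull-back of $\omega_{Y_i}$ at $T_i$. By the \L ojasiewicz inequality, $\theta_t\ge e^{Cl}\omega_W$. By (a) and (b) there are volume forms
\[
\Omega_i=\exp\Big(\sum_Ea_{i,E}\,l_E\Big)dV_i,\qquad \ddbar\log\Omega_i=\dot\theta_t\quad\text{on }M\times(T_{i-1},T_i).
\]
Here $dV_i$ is smooth and positive on $W$, and the discrepancy $a_{i,E}>-1$ vanishes unless $E$ is contracted by $W\to X_i$. The function $\log(\Omega_{i+1}/\Omega_i)$ is $C\omega_{Y_i}$-plurisubharmonic outside a subset of codimension two in the normal space $Y_i$, so it is bounded above:
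\begin{equation}\label{discrep}
\Omega_{i+1}\le C\,\Omega_i,\qquad\text{that is,}\qquad a_{i+1,E}\ge a_{i,E}.
\end{equation}
With $\Omega(t)=\Omega_i$ for $t\in(T_{i-1},T_i]$, the flow is
\begin{equation}\label{ma}
\dot\varphi=\log\frac{\omega(t)^n}{\Omega(t)},\qquad \omega(t)=\theta_t+\ddbar\varphi>0\qquad\text{on }M.
\end{equation}

To regularize it, take a smooth convex function $\chi$ with $\chi(x)=0$ for $x\le-1$ and $\chi(x)=x$ for $x\ge1$, and put $l_{E,\ve}=\log\ve+\chi(l_E-\log\ve)$. Define $l_\ve$, $\Omega_{i,\ve}$ and $\Omega_\ve(t)$ by substituting $l_{E,\ve}$ for $l_E$, and put $\theta_{t,\ve}=\theta_t+\ve\omega_W$. The error we make is
\begin{equation}\label{eta}
\eta_\ve(t):=\dot\theta_t-\ddbar\log\Omega_\ve(t)=-\sum_Ea_{i,E}\,\beta_E,\qquad \beta_E|_M=\ddbar(l_{E,\ve}-l_E).
\end{equation}
The form $\beta_E$ is smooth on $W$, represents $c_1(E)$, is supported in $\{l_E\le1+\log\ve\}$, and satisfies $\beta_E\ge-C\omega_W$.

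We will use the following known elliptic estimates.
\begin{enumerate}
\item[(E)] Let $\theta_{t,\ve}+\ddbar\phi_\ve$ be K\"ahler forms with volume forms $e^{F^+_\ve-F^-_\ve}\omega_W^n$, where $F^\pm_\ve$ are smooth, $F_\ve^\pm\le C$, $\ddbar F_\ve^\pm\ge-C\omega_W$ and $\|e^{-F^-_\ve}\|_{L^p}\le C$ for some $p>1$. Then the oscillation of $\phi_\ve$ is bounded \cite{EGZ,DPa}, and $\ddbar\phi_\ve$ is bounded on compact subsets of $M$ \cite[Appendix B]{BBEGZ}, uniformly in $\ve$.
\end{enumerate}
In our applications, local bounds on all derivatives then follow from \cite{W} and the Schauder estimates.

Next we construct barriers. Fix a small $\alpha>0$. Let $\rho_\ve$ be piecewise affine in $t$, where $\rho_\ve(T_i)$ has supremum zero and $(\theta_{T_i,\ve}+\ddbar\rho_\ve(T_i))^n$ is a constant multiple of $e^{-\alpha l_\ve}\Omega_{1,\ve}$. By (E), a subsequence converges locally smoothly on $M$ to a bounded function $\rho$, and
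\begin{equation}\label{rho}
\omega_\rho:=\theta_t+\ddbar\rho\quad\text{satisfies}\quad\omega_\rho^n\ge c\,e^{-\alpha l}\Omega_1\ge c'\,\Omega(t).
\end{equation}
There are also $\psi_i\in C^\infty(M)$ with $\theta_{T_i}+\ddbar\psi_i\ge c\,\omega_W$ and $Cl\le\psi_i\le cl$. Indeed, $[\theta_{T_i}]$ contains a K\"ahler current with analytic singularities along its null locus \cite{CT}, which is disjoint from $M$. Average its potential with an $\omega_{Y_i}$-plurisubharmonic function having logarithmic poles along $Y_i\setminus M$, as in \cite[Lemma 2.1]{DP}. Let $\psi$ be $e^{A(t-T)}$ times the piecewise affine interpolation of the $\psi_i$. For large $A$ we have $\dot\psi\le0$ and $\theta_t+\ddbar\psi\ge c\,\omega_W$. For large $C_1$, the function $\uphi=\frac12(\rho+\psi)-C_1(1+t)$ therefore satisfies
\begin{equation}\label{sub}
\log\frac{(\theta_t+\ddbar\uphi)^n}{\Omega(t)}\ge1+\sup\partial_t\uphi.
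\end{equation}

Let $\varphi$ be a bounded solution of \eqref{ma}. The arithmetic-geometric means inequality and \eqref{rho} give $\dot\varphi+\frac14\tr_\omega\omega_\rho\ge-C$. Hence, with $\Psi=\varphi-\uphi$ and $C_1$ large,
\begin{gather}
\Box(\varphi-\tfrac12\rho)\ge\tfrac12\tr_\omega\theta_t+\tfrac14\tr_\omega\omega_\rho-C,\label{bar1}\\
\Box\Psi\ge c\tr_\omega\omega_W,\qquad c|l|\le\Psi\le C|l|.\label{bar2}
\end{gather}
The same inequalities hold for the regularized data, uniformly in $\ve$.

\begin{proposition}\label{exist}
Equation \eqref{ma} has a bounded solution with $\varphi(0)=0$ which is smooth on each $M\times[T_{i-1},T_i]$, and $\omega(t)$ is a smooth solution of \eqref{krf} on $M\times[0,T]$. Let $s\in(0,T)$, $f\in C_c^\infty(M)$ and $\lambda_0>0$ satisfy $\omega(s)\pm2\lambda_0\ddbar f>0$. Then for $|\lambda|\le\lambda_0$ there is such a solution $\varphi^\lambda$ on $[s,T]$, with metrics $\omega^\lambda$, starting from $\varphi(s)+\lambda f$.
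\end{proposition}

\begin{proof}
Since $\theta_{t,\ve}$ is K\"ahler, the regularized equation has a solution $\varphi_\ve$ with $\varphi_\ve(0)=0$, smooth on each $W\times[T_{i-1},T_i]$ \cite{TZ,BG}. Its metrics satisfy $\partial_t\omega_\ve=-\Ric(\omega_\ve)+\eta_\ve$. The maximum principle gives $\varphi_\ve\ge\rho_\ve-C$. Jensen's inequality gives $\int\dot\varphi_\ve\,\Omega_\ve(t)\le C$. Since $C\omega_W$-plurisubharmonic functions with supremum zero are bounded in every $L^q$, it follows that $\varphi_\ve\le C$.

By \eqref{eta} we have $\pm\eta_\ve\le A(\ddbar l_\ve+C\omega_W)$ for some $A$. Let $S$ be either $\tr_{\omega_W}\omega_\ve$ or $\tr_{\omega_\ve}\omega_W$. The parabolic Aubin-Yau and Chern-Lu inequalities give in both cases
\[
\Box\log S\le C\tr_{\omega_\ve}\omega_W+A\Delta l_\ve .
\]
For large $A'$, the function $\log S+Al_\ve-A'\Psi_\ve$ is thus a subsolution which is uniformly bounded above at $t=0$ and tends to $-\infty$ along $W\setminus M$. Hence $e^{Cl}\omega_W\le\omega_\ve\le e^{-Cl}\omega_W$.

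On a given compact subset of $M$ we have $\eta_\ve=0$ for small $\ve$. There $\omega_\ve$ solves \eqref{krf} on all of $[0,T]$, and in particular is smooth across the $T_i$. The local estimates of \cite{ShW} bound all its derivatives, and we pass to a limit. For $\varphi^\lambda$, restart the regularized flow from $\varphi_\ve(s)+\lambda f$.
\end{proof}

Let $K(x,t;y,s)$ be the minimal heat kernel of $(M,\omega(t))$, the increasing limit of the Dirichlet kernels of an exhaustion. Put
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,\omega(s)^n,\qquad P_{t,s}f(x)=\int_Mf\,d\nu_{x,t;s}.
\]

\begin{lemma}\label{mp}
Let $w$ be continuous on $M\times[s,t]$ and smooth except at finitely many times.
\begin{enumerate}
\item[(i)] If $w$ is bounded above and $\Box w\le0$, then $\sup w(t)\le\sup w(s)$. In particular $P_{t,s}1=1$.
\item[(ii)] If $w$ is bounded below and $\Box w\ge0$, then $w(t)\ge P_{t,s}w(s)+\int_s^tP_{t,r}\Box w\,dr$.
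\item[(iii)] Suppose that $w^2\le S$ with $\Box S\ge0$, and that $\Box w\le g$ with $\int_s^tP_{t,r}|g|\,dr<\infty$. Then $w(t)\le P_{t,s}w(s)+\int_s^tP_{t,r}g\,dr$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply the classical maximum principle to $w-\ve\Psi$; this also works for continuous viscosity subsolutions. For (ii) and (iii), represent $w(x,t)$ by Green's formula on the domains of the exhaustion. The lateral boundary contributes $\int w\,d\mu_j$, where the mass of $\mu_j\ge0$ tends to zero because $P_{t,s}1=1$. This gives (ii). In (iii) we have $\int S\,d\mu_j\le S(x,t)$, so $\int|w|\,d\mu_j\to0$ by the Cauchy-Schwarz inequality.
\end{proof}

If $\varphi'$ is another bounded solution of \eqref{ma}, concavity of $\log\det$ gives $\Box(\varphi'-\varphi)\le0$. So bounded solutions are unique, and ours is the weak flow of \cite{ST,BG}. The same inequality gives
\begin{equation}\label{tangent}
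\varphi^\lambda(t)-\varphi(t)\le\lambda P_{t,s}f.
\end{equation}

We now combine concavity with parabolic scaling. For $c$ near $1$ and $\sigma=t-s$, put
\[
\omega^{\lambda,c}(t)=c\,\omega^\lambda(s+\sigma/c),\qquad G^{\lambda,c}(t)=c\lambda f+\int_s^t\log\frac{\omega^{\lambda,c}(r)^n}{\omega(s)^n}\,dr .
\]
Then $\omega^{\lambda,c}=c\,\omega(s)-\sigma\Ric(\omega(s))+\ddbar G^{\lambda,c}$ and
\begin{equation}\label{G}
G^{\lambda,c}(t)=c\Big(\varphi^\lambda(s+\sigma/c)-\varphi(s)+\int_s^{s+\sigma/c}\log\frac{\Omega(r)}{\omega(s)^n}\,dr\Big)+n\sigma\log c.
\end{equation}

\begin{lemma}\label{scale}
Let $s<t<T$ and $a\in\mathbb R$. For small $h>0$ and $\lambda_\pm=\pm ah/(1\pm h)$,
\[
G^{\lambda_+,1+h}(t)+G^{\lambda_-,1-h}(t)-2G^{0,1}(t)\le0 .
\]
Moreover $R\ge-n/t$ on $M\times(0,T]$, and for each $t_0>0$ we have $\omega(t)^n\le C\,\Omega_1$ on $M\times[t_0,T]$.
\end{lemma}

\begin{proof}
Call the left side $H$. It vanishes at time $s$. Concavity gives $\Box(G^{\lambda,c}-G^{0,1})\le(c-1)\tr_\omega\omega(s)$, so $\Box H\le0$. By \eqref{G}, $H$ differs by a bounded function from $\sum_{s<T_i<T}m_i\log(\Omega_{i+1}/\Omega_i)$, where $m_i\ge0$ is a second difference of the convex function $c\mapsto(\sigma-c(T_i-s))_+$. So $H$ is bounded above by \eqref{discrep}, and $H\le0$ by Lemma \ref{mp}.

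Take $a=0$, divide by $h^2$ and let $h\to0$. This gives $\sigma^2R+n\sigma\ge0$, and we let $s\to0$. Finally, we may assume $t_0<T_1$. Since $\varphi$ is bounded and $\ddot\varphi=-R\le n/t$, we get $\dot\varphi(t_0)\le C$. Now integrate $\partial_t\log\omega^n=-R$.
\end{proof}

The same proof shows that $\omega^\lambda$ has scalar curvature at least $-n/(t-s)$, and volume form at most $C\,\Omega_1$ for $t$ bounded away from $s$.

\begin{lemma}\label{cont}
$\varphi$ extends continuously to $W\times(0,T]$, and $\varphi(t)$ is pulled back from $Z_t$. The same holds for $\varphi^\lambda$ on $W\times(s,T]$.
\end{lemma}

\begin{proof}
By Lemma \ref{scale}, $\omega(t)^n/\omega_{Z_t}^n\in L^p(\omega_{Z_t}^n)$ for some $p>1$. On a normal compact K\"ahler space, bounded potentials with such Monge-Amp\`ere measures are continuous, by Cho and Choi \cite[Theorem 1.3]{CC}. So $\varphi(t)$ is continuous on $Z_t$.

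Let $t_j\to t$. Hartogs' lemma gives $\limsup_j\sup_W(\varphi(t_j)-\varphi(t))\le0$. For the other direction let $0<\ve'<\ve$ be small. For large $j$ we have $\theta_{t_j}\ge(1-\ve)\theta_t$. The function
\[
\varphi(t_j)-(1-3\ve)\varphi(t)-\ve\rho(t)-\ve'\psi(t)
\]
attains its minimum at a point of $M$, where $\omega(t_j)\ge\ve\,\omega_\rho$. By \eqref{rho} and the volume bound, this point lies in a compact subset of $M$ depending only on $\ve$. There $\varphi(t_j)\to\varphi(t)$ uniformly. Letting $\ve'\to0$ gives $\varphi(t_j)\ge\varphi(t)-C\ve-o(1)$ on $M$. The proof for $\varphi^\lambda$ is identical.
\end{proof}

The next lemma substitutes for a lower bound on $\eta_\ve$, which fails when a discrepancy is positive.

\begin{lemma}\label{L1}
Let $\omega_\ve\in[\theta_{t,\ve}]$ be K\"ahler forms whose potentials are uniformly bounded and converge in $C^\infty_{\rm loc}(M)$. Then $\int_W|\eta_\ve(t)|_{\omega_\ve}\,\omega_\ve^n$ is bounded independently of $t$ and $\ve$, and tends to zero as $\ve\to0$.
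\end{lemma}

\begin{proof}
Suppose $a_{i,E}\ne0$. Then $E\cdot[\theta_t]^{n-1}=0$, because $\theta_t$ comes from $X_i$. Since $\beta_E\ge-C\omega_W$,
\[
\int_W|\beta_E|\,\omega_\ve^n\le n\,c_1(E)\cdot[\theta_{t,\ve}]^{n-1}+C\int_{\{l_E\le1+\log\ve\}}\omega_W\wedge\omega_\ve^{n-1}.
\]
The first term is $O(\ve)$ and the second is bounded. The limit $\omega$ has bounded potential, so $\int_M\omega_W\wedge\omega^{n-1}=[\omega_W]\cdot[\theta_t]^{n-1}$, which is the limit of the total masses. Thus no mass escapes to $W\setminus M$, and the second term tends to zero.
\end{proof}

\begin{lemma}\label{schwarz}
Let $a=\frac12(T_{N-1}+T)$. Then $\tr_{\omega(t)}\theta_T\le e^{C/(t-a)}$ for $t\in(a,T]$. Hence, by truncation, $\omega(t)\ge c_t\,\omega_{Z_t}$ with $c_t>0$ for every $t\in(0,T]$.
\end{lemma}

\begin{proof}
Put $S=\tr_{\omega_\ve}\theta_T$. Locally $\theta_T$ is the pull-back of a smooth ambient K\"ahler metric, so the Chern-Lu inequality gives $\Box\log(1+S)\le CS+|\eta_\ve|$. On $[a,T]$ we have $\theta_t\ge\frac12\theta_T$. By \eqref{bar1}, for large $A$,
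\[
\Box\big((t-a)\log(1+S)-A(\varphi_\ve-\tfrac12\rho_\ve)\big)\le C+T|\eta_\ve|.
\]
So $(t-a)\log(1+S)\le C+Tw_\ve$, where $\Box w_\ve=|\eta_\ve|$ on $W$ and $w_\ve(a)=0$. From $\Box\ddot\varphi_\ve=-|\partial_t\omega_\ve|^2\le-\ddot\varphi_\ve^{\,2}/n$ we get $\partial_t\log\omega_\ve^n=\ddot\varphi_\ve\le n/(t-T_{N-1})$. Therefore $\int_Ww_\ve\,\omega_\ve^n\le C\int_a^T\int_W|\eta_\ve|\,\omega_\ve^n\,dt$, which tends to zero by Lemma \ref{L1}.
\end{proof}

Finally we record cut-off functions. Let $\omega\in[\theta_t]$ have bounded potential and be smooth and K\"ahler on $M$. Since $|\Delta l|\le C\tr_\omega\omega_W$ is integrable, testing against $(2j-|l|)_+$ gives $\int_{\{|l|<2j\}}|\nabla l|^2\omega^n\le Cj$. So a fixed function of $l/j$ defines $\zeta_j\in C^\infty_c(M)$, increasing to $1$, with
\begin{equation}\label{cutoff}
\int_M|\nabla\zeta_j|^2\,\omega^n\le C/j.
\end{equation}

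\section{The gradient estimate}\label{secgrad}

The purpose of this section is to prove the following proposition. Although $|\nabla u|^2$ is a subsolution on $M$, Lemma \ref{mp} does not apply to it until we know that it is bounded.

\begin{proposition}\label{grad}
Let $s,f,\lambda_0$ be as in Proposition \ref{exist} and $u(t)=P_{t,s}f$. Let $L$ be the supremum of $|\nabla f|^2$ with respect to the metrics $\omega(s)+\lambda\ddbar f$, $|\lambda|\le\lambda_0$. Then on $M\times[s,T]$,
\[
|\nabla u|^2\le L,\qquad -\tfrac12L\lambda^2\le\varphi^\lambda-\varphi-\lambda u\le0 .
\]
\end{proposition}

We first prove it for a discretized flow. Fix $t$ and a partition $s=t_0<\dots<t_m=t$ containing all the $T_i$ in $(s,t)$, and write $\delta=t_k-t_{k-1}$ at step $k$. Starting from $\varphi_{0,\ve}=\varphi_\ve(s)+\lambda f$, use the theorem of Aubin and Yau to solve
\begin{equation}\label{scheme}
\frac{\varphi_{k,\ve}-\varphi_{k-1,\ve}}{\delta}=\log\frac{\omega_{k,\ve}^n}{\Omega_\ve(t_k)},\qquad \omega_{k,\ve}=\theta_{t_k,\ve}+\ddbar\varphi_{k,\ve}>0\quad\text{on }W.
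\end{equation}
Comparison with $\rho_\ve$ and Jensen's inequality bound $\varphi_{k,\ve}$, as in Proposition \ref{exist}, independently of $\ve$, $\lambda$ and the partition. By (E), and uniqueness of bounded solutions \cite{EGZ}, $\varphi_{k,\ve}$ converges in $C^\infty_{\rm loc}(M)$ as $\ve\to0$. The limit $\varphi_k=\varphi_k^\lambda$ solves \eqref{scheme} on $M$ with $\ve=0$, and we write $\omega_k$ for its K\"ahler form.

\begin{lemma}\label{discrete}
There are functions $u_k\in C^\infty(M)$ such that $|\nabla u_k|^2\le L$ with respect to $\omega_k|_{\lambda=0}$, and
\[
-\tfrac12L\lambda^2\le\varphi_k^\lambda-\varphi_k^0-\lambda u_k\le0 .
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on the partition, but not on $\ve$ or $\lambda$. At step $k$, norms, Laplacians and integrals refer to $\omega_{k,\ve}$ on $W$, or to $\omega_k$ on $M$. By \eqref{discrep}, $\omega_{k,\ve}^n\le C\omega_{k-1,\ve}^n$ for $k\ge2$. Also $\omega_{k,\ve}^n\to\omega_k^n$ in $L^1$. We will use the following consequence of \eqref{cutoff}:
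\begin{equation}\label{liouville}
\text{if }w\ge0,\ \Delta w\ge cw\text{ weakly on }M,\text{ and }w\in L^\infty\text{ or }\nabla w\in L^2,\text{ then }w=0 .
\end{equation}
Here $c>0$ and $w$ is locally Lipschitz. To see it, test with $\zeta_j^2w$ in the first case and with $\zeta_j\min(w,1)$ in the second.

The solution of \eqref{scheme} depends smoothly on $\lambda$. Put $u_{k,\ve}=\partial_\lambda\varphi_{k,\ve}$ and $U_{k,\ve}=-\partial_\lambda^2\varphi_{k,\ve}$. Omitting $\ve$, and writing $A=|(u_k)_{ij}|$ and $B=|(u_k)_{i\bar j}|$, we have $u_0=f$, $U_0=0$ and
\[
(1-\delta\Delta)u_k=u_{k-1},\qquad(1-\delta\Delta)U_k=U_{k-1}+\delta B^2 .
\]
Thus $|u_k|\le\sup|f|$, $|\Delta u_k|\le C$ and $U_k\ge0$. With $Q_k=|\nabla u_k|^2_{\omega_k}$, integration by parts gives
\begin{equation}\label{ints}
\int_WB^2=\int_W(\Delta u_k)^2\le C,\qquad\int_WQ_k\le C,\qquad\int_WU_k\le C.
\end{equation}
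By local regularity and \eqref{liouville}, $u_{k,\ve}$ converges in $C^\infty_{\rm loc}(M)$ to a function $u_k$, for each $\lambda$.

From \eqref{scheme} we have $\Ric(\omega_k)=(\omega_{k-1}-\omega_k)/\delta+\eta_\ve$. Let $V$ be the $(1,0)$ gradient of $u_k$. Bochner's formula gives
\begin{align}
\delta\Delta Q_k&=\delta(A^2+B^2)+Q_k-2\re V(u_{k-1})+|V|^2_{\omega_{k-1}}+\delta\,\eta_\ve(V,\ov V)\notag\\
&\ge\delta(A^2+B^2)+Q_k-Q_{k-1}-\delta|\eta_\ve|Q_k.\label{dbochner}
\end{align}
We claim that for each fixed $\lambda$ the limiting functions satisfy
\begin{equation}\label{claim}
Q_k\le L\ \text{ on }M,\qquad\lim_{\ve\to0}\int_M(U_{k,\ve}+Q_k-L)_+\,\omega_{k,\ve}^n=0 .
\end{equation}
For $k=0$ the first statement is clear and the integrand vanishes. Assume \eqref{claim} for $k-1$.

\emph{Step 1: the gradient bound.} On $W$ put $q=Q_k/\Lambda$, for a large constant $\Lambda$. Since $|\nabla Q_k|^2\le Q_k(A+B)^2$, inequality \eqref{dbochner} gives
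\[
\Lambda\,\Delta\log(1+q)+\frac{Q_{k-1}}\delta+\Lambda|\eta_\ve|\ \ge\ \frac{A^2+B^2-2qAB}{(1+q)^2}\ \ge\ \frac{A^2}{2(1+q)^2}-2B^2 .
\]
Integrate over $W$, and use \eqref{ints} and Lemma \ref{L1}. Letting first $\ve\to0$ and then $\Lambda\to\infty$, we find that in the limit $\int_M(A^2+B^2)<\infty$. So $w=(\sqrt{Q_k}-\sqrt L)_+$ has $\nabla w\in L^2(M)$. Where $w>0$, the limit of \eqref{dbochner} and $|\nabla Q_k|^2\le2Q_k(A^2+B^2)$ give
\[
\delta\Delta w\ge\frac{Q_k-L}{2\sqrt{Q_k}}\ge\frac w2 .
\]
Hence $Q_k\le L$ by \eqref{liouville}.

\emph{Step 2: $B^2$ does not concentrate.} Since $\nabla u_k$ is bounded and $B\in L^2$, Stokes' theorem and \eqref{cutoff} give $\int_M\zeta_j(\ddbar u_k)^2\wedge\omega_k^{n-2}\to0$. Thus $\int_MB^2=\int_M(\Delta u_k)^2$. The functions $\Delta u_{k,\ve}$ are uniformly bounded, so \eqref{ints} now shows that $\int_WB_\ve^2\to\int_MB^2$.

\emph{Step 3: the second variation.} Put $h_\ve=U_{k-1,\ve}+\delta B_\ve^2$ on $W$ and $h=L-Q_{k-1}+\delta B^2\ge0$ on $M$. By Step 2 and the induction hypothesis,
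\[
\lim_{j\to\infty}\limsup_{\ve\to0}\int_W(h_\ve-\zeta_jh)_+=0 .
\]
Solve $(1-\delta\Delta)w_\ve=\zeta_jh$ on $W$. The inverse of $1-\delta\Delta$ preserves positivity and integrals, so $\int_W(U_{k,\ve}-w_\ve)_+\le\int_W(h_\ve-\zeta_jh)_+$. For fixed $j$ the $w_\ve$ are uniformly bounded, and they converge on $M$ to the bounded solution $w$ of $(1-\delta\Delta)w=\zeta_jh$. By \eqref{dbochner}, $(1-\delta\Delta)(L-Q_k)\ge h$, so $w\le L-Q_k$ by \eqref{liouville}. Letting $\ve\to0$ and then $j\to\infty$ proves \eqref{claim}.

Finally,
\[
\varphi_{k,\ve}^\lambda-\varphi_{k,\ve}^0-\lambda u_{k,\ve}|_{\lambda=0}=-\int_0^\lambda(\lambda-\mu)\,U_{k,\ve}|_{\lambda=\mu}\,d\mu .
\]
By \eqref{claim}, \eqref{ints} and dominated convergence in $\mu$, the contribution of $(U_{k,\ve}-L)_+$ tends to zero in $L^1_{\rm loc}(M)$. The lemma follows, with $u_k$ taken at $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{grad}]
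Let $0<\kappa<1$. We claim that for sufficiently fine partitions
\[
\varphi_k^\lambda\ge(1-\kappa)\varphi^\lambda(t_k)+\kappa\uphi(t_k),\qquad\varphi^\lambda(t_k)\ge(1-\kappa)\varphi^\lambda_k+\kappa\uphi(t_k).
\]
Both hold for $k=0$, if $C_1$ is large, and both hold outside a compact set independent of the partition. Call the right side of the first inequality $\phi_k$, and suppose that this inequality first fails at step $k$. At a negative minimum of $\varphi_k^\lambda-\phi_k$, concavity and \eqref{sub} give
\[
\frac{\phi_k-\phi_{k-1}}\delta>\frac{\varphi^\lambda_k-\varphi^\lambda_{k-1}}\delta\ge\log\frac{(\theta_{t_k}+\ddbar\phi_k)^n}{\Omega(t_k)}\ge\frac{\phi_k-\phi_{k-1}}\delta+\kappa-C_\kappa\delta ,
\]
which is impossible for small $\delta$. The second inequality is proved in the same way. So $\varphi_m^\lambda\to\varphi^\lambda(t)$ locally uniformly on $M$ as the mesh tends to zero.

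By Lemma \ref{discrete}, $u_m$ is within $L|\lambda|/2$ of $(\varphi_m^\lambda-\varphi_m^0)/\lambda$. Hence it converges locally uniformly to a function $u'$ with $\varphi^\lambda(t)-\varphi(t)\ge\lambda u'-\frac12L\lambda^2$. Comparing with \eqref{tangent} for both signs of $\lambda$ gives $u'=u(t)$. The inequality $\sqrt{-1}\partial u_m\wedge\ov\partial u_m\le L\omega_m$ passes to the limit by weak lower semicontinuity.
\end{proof}

\begin{corollary}\label{feller}
For $f\in C_c^\infty(M)$, the function $P_{t,s}f$ extends continuously to $W\times(s,T]$, and at time $t$ it is pulled back from $Z_t$.
\end{corollary}

\begin{proof}
It is the uniform limit of $(\varphi^\lambda-\varphi)/\lambda$, and Lemma \ref{cont} applies.
\end{proof}

\section{Estimates on the heat kernel}\label{secheat}

From now on we fix a small $t_0>0$ and consider times in $[t_0,T]$, where $R\ge-C_0$ with $C_0=n/t_0$. The constants $C$ in the statements of this section depend only on $n$, $t_0$ and an upper bound for $T$. We abbreviate $\nu_r=\nu_{x,t;r}$.

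The density $K$ of $\nu_r$ solves $-\partial_rK=\Delta K-RK$. The maximum principle for the Dirichlet kernels shows that $K$ is bounded away from its pole. So \eqref{cutoff} gives $\int|\nabla\zeta_j|^2d\nu_r\to0$, locally uniformly in $r<t$.

The next two lemmas are well known for flows on compact manifolds \cite{HN,Ba}.

\begin{lemma}\label{poincare}
If $f$ is bounded and locally Lipschitz on $M$, then
\[
2(t-s)|\nabla P_{t,s}f|^2\le P_{t,s}(f^2)-(P_{t,s}f)^2\le2(t-s)P_{t,s}|\nabla f|^2_{\omega(s)} .
\]
The first inequality holds for every bounded measurable $f$.
\end{lemma}

\begin{proof}
Let $f\in C^\infty_c(M)$ and $u(r)=P_{r,s}f$. The middle term equals $2\int_s^tP_{t,r}|\nabla u|^2dr$. The integrand is nonincreasing in $r$, because $|\nabla u|^2$ is a bounded subsolution by \eqref{bochner} and Proposition \ref{grad}. In general, multiply $f$ by $\zeta_j$ and mollify.
\end{proof}

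\begin{lemma}\label{fisher}
For $t_0\le s<t$,
\[
\int(R+C_0)\,d\nu_s+\int_{t_0}^s\!\int|\Ric|^2\,d\nu_r\,dr+\int|\nabla\log K|^2\,d\nu_s\le\frac C{t-s}.
\]
\end{lemma}

\begin{proof}
By \eqref{evol} and Lemma \ref{mp}(ii), $m(r)=\int R\,d\nu_r$ lies in $[-C_0,R(x,t)]$ and
\[
m(r_2)-m(r_1)\ge\int_{r_1}^{r_2}\!\!\int|\Ric|^2\,d\nu_r\,dr\ge\frac1n\int_{r_1}^{r_2}m^2\,dr .
\]
Hence $m(s)\le n/(t-s)$, which bounds the first two terms.

Let $f\in C_c^\infty(M)$, $u(r)=P_{r,s}f$ and $\sigma=r-s$. By \eqref{G} and Proposition \ref{grad},
\[
G^{\lambda,c}-G^{0,c}\ge c\lambda\,u(s+\sigma/c)-\tfrac12cL\lambda^2 .
\]
Insert this in Lemma \ref{scale}, divide by $h^2$ and let $h\to0$. We obtain $\sigma^2R+n\sigma+2a\sigma\Delta u+La^2\ge0$ for all $a$. Therefore
\[
Q=\sigma^2R+n\sigma+2a\sigma\Delta u+a^2\big(P_{r,s}|\nabla f|^2-|\nabla u|^2\big)
\]
is bounded below. It vanishes at $r=s$, and $\Box Q\ge|\sigma\Ric+\omega+a\ddbar u|^2\ge0$ by \eqref{bochner} and \eqref{evol}. So $Q\ge0$ for all $a$, and
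\begin{equation}\label{lap}
(\Delta u)^2\le(R+n/\sigma)\,P_{r,s}|\nabla f|^2 .
\end{equation}
Outside the support of $f$ we have $P_{r,s}|\nabla f|^2\le C_f\,\sigma$, by Lemma \ref{mp}(i). Thus $(\Delta u)^2\le C_f(1+R+C_0)$ everywhere, and Lemma \ref{mp}(iii) applies to $\pm\Delta u$. Use it on $[s,t']$, where $t'=(s+t)/2$, and integrate against $\nu_{t'}$:
\begin{equation}\label{dual}
\Big|\int\Delta f\,d\nu_s\Big|\le\int|\Delta u|\,d\nu_{t'}+\int_s^{t'}\!\!\int|\Ric|\,|\nabla\partial u|\,d\nu_r\,dr\le\frac{C}{\sqrt{t-s}}\,\|\nabla f\|_{L^2(\nu_s)} .
\end{equation}
In the last step we used \eqref{lap}, the first part of the proof, and $\iint|\nabla\partial u|^2d\nu_r\,dr\le\int|\nabla f|^2d\nu_s$. The latter is Lemma \ref{mp}(ii) for $-|\nabla u|^2$.

Now take $f=\log(1+\zeta_j^2K/\ve)$, and put
\[
I_j^2=\int\frac{\zeta_j^2|\nabla K|^2}{\ve+\zeta_j^2K}\,\omega(s)^n,\qquad e_j^2=\frac1\ve\int K^2|\nabla\zeta_j|^2\,\omega(s)^n .
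\]
After integration by parts, \eqref{dual} gives $I_j^2-2I_je_j\le C(t-s)^{-1/2}(I_j+2e_j)$. Let $j\to\infty$, so that $e_j\to0$, and then let $\ve\to0$.
\end{proof}

For $f\in C_c^\infty(M)$ we have $\frac d{dr}\int f\,d\nu_r=-\int\Delta f\,d\nu_r$. So \eqref{dual} gives, for $r_1<r_2<t$,
\begin{equation}\label{mean}
\Big|\int f\,d\nu_{r_2}-\int f\,d\nu_{r_1}\Big|\le C\int_{r_1}^{r_2}\Big(\frac1{t-r}\int|\nabla f|^2_{\omega(r)}\,d\nu_r\Big)^{1/2}dr .
\end{equation}
By approximation this holds for every bounded locally Lipschitz $f$.

To compare the metric at a time $t^*$ with the earlier ones, define for $r\le t^*$
\[
v(r)=\int_r^{t^*}(t^*-r')\,(R(r')+C_0)\,dr'\ \ge0 .
\]
Since $\partial_r\Ric=\ddbar R$, integration by parts in time gives
\begin{equation}\label{v}
\ddbar v=\omega(r)-(t^*-r)\Ric-\omega(t^*),\qquad\Box v=\tr_{\omega(r)}\omega(t^*)-n-C_0(t^*-r).
\end{equation}

\begin{proposition}\label{conc}
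For all $x\in M$ and $t_0\le s<t$,
\[
\int_Md_t(x,y)\,d\nu_{x,t;s}(y)\le C\sqrt{t-s}.
\]
\end{proposition}

\begin{proof}
Take $t^*=t$. Since $v\ge0$ and $v(t)=0$, Lemma \ref{mp}(ii) applied to $v+Cr$ gives
\[
\int_{t-\sigma}^t\int\tr_{\omega(r)}\omega(t)\,d\nu_r\,dr\le C\sigma .
\]
The function $f=\min(d_t(x,\cdot),j)$ satisfies $|\nabla f|^2_{\omega(r)}\le\tr_{\omega(r)}\omega(t)$. By \eqref{mean}, $\int f\,d\nu_r$ changes by at most $C\sqrt\sigma$ between $r=t-\sigma$ and $r=t-\sigma/2$. It tends to zero as $r\to t$. Sum over dyadic $\sigma$ and let $j\to\infty$.
\end{proof}

\section{The metric completion}\label{seccomp}

We now prove part (ii) of Theorem \ref{main}, together with continuity from the right in part (iv).

\begin{proposition}\label{equi}
Let $t_j\to t\in(0,T]$. Suppose that $x_j,y_j\in M$ converge in $W$ to points with the same image in $Z_t$. Then $d_{t_j}(x_j,y_j)\to0$.
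\end{proposition}

\begin{proof}
Take $t_0\le s<t$, and put $\mu_j=\nu_{x_j,t_j;s}$ and $\mu_j'=\nu_{y_j,t_j;s}$. By \eqref{rho}, \eqref{bar2} and Lemma \ref{scale}, we have $\tr_\omega\omega_\rho\ge ce^{-\alpha l/n}\ge c'\Psi$. So \eqref{bar1} and Lemma \ref{mp}(ii) give $\int_s^{t_j}P_{t_j,r}\Psi\,dr\le C$. The integrand is nondecreasing in $r$, and hence
\begin{equation}\label{tight}
P_{t_j,s}\Psi\le C/(t_j-s)\quad\text{on }M .
\end{equation}
Thus $\mu_j$ and $\mu'_j$ are tight on $M$. Their densities are nonnegative solutions of the conjugate heat equation with mass one, so they are locally bounded in $C^1$ by interior estimates. They are therefore precompact in $L^1$. By Corollary \ref{feller}, $\int f\,d(\mu_j-\mu_j')\to0$ for every $f\in C_c^\infty(M)$. It follows that $\mu_j-\mu'_j\to0$ in total variation. By Proposition \ref{conc},
\[
\min(1,d_{t_j}(x_j,y_j))\le\int\min(1,d_{t_j}(x_j,\cdot))\,d\mu_j'+\int d_{t_j}(y_j,\cdot)\,d\mu_j'\le2C\sqrt{t-s}+o(1).
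\]
Now let $s\to t$.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorem \ref{main}]
By Proposition \ref{equi}, the functions $d_t$, $t\in[t_0,T]$, extend to an equicontinuous family of pseudometrics on $W$. This family is uniformly bounded, since $W$ is compact and connected. Moreover $d_t$ descends to a continuous pseudometric on $Z_t$. By Lemma \ref{schwarz}, smooth functions on $Z_t$ are Lipschitz for $d_t$, so $d_t$ separates points. A continuous metric on a compact space induces its topology, and $M$ is dense in $Z_t$.
\end{proof}

\begin{lemma}\label{right}
For $x,y\in M$, the function $t\mapsto d_t(x,y)$ is continuous from the right. Its limit from the left at $t$ exists and is at most $d_t(x,y)$.
\end{lemma}

\begin{proof}
It is upper semicontinuous, being an infimum of lengths of paths in $M$. The metrics are uniformly equivalent near $y$ and their diameters are bounded, so $d_{t'}(y,\cdot)\le C_y\,d_t(y,\cdot)$ for all $t,t'\in[t_0,T]$. By Proposition \ref{conc},
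\begin{equation}\label{near}
|P_{t,s}f(y)-f(y)|\le C_y\sqrt{t-s}\quad\text{if $f$ is $1$-Lipschitz for some }d_{t'} .
\end{equation}
Take $f=d_s(x,\cdot)$. By Lemma \ref{poincare}, $P_{t,s}f$ is $1$-Lipschitz for $d_t$. Hence $d_s(x,y)\le d_t(x,y)+(C_x+C_y)\sqrt{t-s}$ for $s<t$, and the lemma follows.
\end{proof}

\section{Estimates on lengths of paths before a surgery}\label{secleft}

It remains to exclude shortcuts near the exceptional set which disappear at the last moment. By truncation it is enough to treat the final time.

\begin{theorem}\label{left}
For $x,y\in M$ we have $\lim_{t\to T^-}d_t(x,y)=d_T(x,y)$.
\end{theorem}

The idea is as follows. Suppose that the flow split off a flat factor $\mathbb C$ along a minimizing path, and that $\omega(T)$ stretched this factor by a definite amount. By \eqref{v}, the function $v$ would be uniformly strictly superharmonic on $\mathbb C$, which contradicts $v\ge0$. We will only have an almost parallel vector field, and we imitate translation along it by adding a drift to the heat equation.

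Let $x\ne y$, and let $\ell>0$ be the limit in the theorem. Suppose for contradiction that $d_T(x,y)>(1+4\kappa)\ell$ with $\kappa>0$. Smoothing $d_T(x,\cdot)$, we find a bounded $u\in C^\infty(M)$ with
\[
|\nabla u|_{\omega(T)}\le1,\qquad u(y)-u(x)>(1+4\kappa)\ell .
\]
Define $v$ with $t^*=T$. Near $T$ we have $\ddot\varphi=-R\le C_0$, so
\[
v(r)=(T-r)\dot\varphi(r)+\varphi(r)-\varphi(T)+\tfrac12C_0(T-r)^2\le2\varphi(r)-\varphi(2r-T)-\varphi(T)+C_0(T-r)^2 .
\]
By Lemma \ref{cont}, $v(r)\to0$ uniformly as $r\to T$. Given a small $\tau>0$, we can thus choose $t\in(T-\tau,T)$ with $v(t)\le\tau$ on $M$.

We now rescale, keeping the same notation. The flow becomes $\tau^{-1}\omega(t+\tau r)$ for $r\in[-4,0]$. Replace $u$ by $u/\sqrt\tau$ and $v$ by $v/\tau+(n+1)(r+4)$, and put $\omega_T=\omega(T)/\tau$ and $T'=(T-t)/\tau\in(0,1)$. For small $\tau$,
\begin{equation}\label{resc}
\begin{gathered}
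R\ge-1,\qquad P_{0,-1}R\le C,\qquad\sqrt{-1}\partial u\wedge\ov\partial u\le\omega_T,\qquad v\ge0,\qquad v(0)\le C,\\
\Box v\ge\tr_\omega\omega_T,\qquad\ddbar v=\omega-(T'-r)\Ric-\omega_T .
\end{gathered}
\end{equation}
Lemma \ref{poincare}, inequality \eqref{mean} and the bound for $\nabla\log K$ are invariant under this scaling.

We will choose large constants $\Lambda$, $A$, $m$ and a small constant $\delta$, in this order. Below, $C$ is independent of these and of $\tau$, while $C_\Lambda$ may depend on $\Lambda$. The symbol $o(1)$ refers to $\tau\to0$ with the four constants fixed.

Put $b(r)=P_{r,-4}\big(d_{-4}(x,\cdot)\big)$ and $\cE=1-|\nabla b|^2$. Then $0\le\cE\le1$ by Lemma \ref{poincare}, and $\Box\cE=|\nabla\partial b|^2$. So for $-3\le r_1<r_2\le0$,
\begin{equation}\label{split}
P_{r_2,r_1}\cE+\int_{r_1}^{r_2}P_{r_2,r}|\nabla\partial b|^2\,dr\le\cE(r_2).
\end{equation}
We write $\av_\gamma$ for the average along a path $\gamma$ at time $0$.

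\begin{lemma}\label{arc}
Let $u_0=\int_{-3}^{-2}P_{0,r}u\,dr$. Then $|\nabla u_0|\le C$ and
\begin{equation}\label{var}
\int_{-3}^{-2}\!\int|u-u_0(p)|^2\,d\nu_{p,0;r}\,dr\le C\qquad(p\in M).
\end{equation}
For small $\tau$ there is a unit speed path $\gamma:[0,A]\to(M,\omega(0))$ such that
\[
u_0(\gamma(A))-u_0(\gamma(0))\ge(1+2\kappa)A,\qquad\av_\gamma\big(\cE+|\gamma'-\nabla b|^2\big)=o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{resc} and Lemma \ref{mp}(ii), $\int_{-3}^{-2}P_{0,r}|\nabla u|^2dr\le C$. The first two assertions then follow from Lemma \ref{poincare} and \eqref{mean}.

Take a smooth unit speed path $\Gamma$ from $x$ to $y$ of length $(\ell+o(1))/\sqrt\tau$ at time $0$. By \eqref{near}, the function $b(0)$ increases by $(\ell+o(1))/\sqrt\tau$ along $\Gamma$, and $u_0$ increases by at least $1+3\kappa$ times the length. Hence
\[
\cE+|\Gamma'-\nabla b|^2=2(1-db(\Gamma'))
\]
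has average $o(1)$. Cut $\Gamma$ into arcs of length $A$ and a remainder. Since $|\nabla u_0|\le C$, the function $u_0$ increases by at least $(1+2\kappa)A$ on a definite proportion of the arcs. One of these has both properties.
\end{proof}

Add a constant to $u$ so that $u_0(\gamma(0))=0$; then $|u_0|\le CA$ on $\gamma$. Compose $u$ with a smooth bounded $1$-Lipschitz function which is the identity on $[-CA,CA]$, and leave $u_0$ unchanged. After enlarging $C$ we then have $|u|\le CA$, while \eqref{resc} still holds and \eqref{var} holds for $p\in\gamma$.

Let $V$ be the $(1,0)$ gradient of $b$. Write $Dw=V(w)=\langle\partial w,\partial b\rangle$ and $\ov Dw=\ov V(w)$. For $\xi\in\mathbb C$ with $|\xi|\le\Lambda$, define
\[
\Box_\xi=\Box\ \text{ for }r<-1,\qquad\Box_\xi=\Box-\xi D-\bar\xi\,\ov D\ \text{ for }r>-1 .
\]
Let $h$ be a bounded complex function on $M\times[-3,-2]$, extended by zero to later times. We solve $\Box_\xi w=h$ with $w(-3)=0$ as follows. Up to time $-1$ put $w(r')=\int_{-3}^{r'}P_{r',r}h\,dr$, and on $[-1,0]$ iterate Duhamel's formula. By the first inequality of Lemma \ref{poincare}, $dw$ is bounded on $[-3,-1]$, and the iteration converges to a power series in $\xi,\bar\xi$ with
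\begin{equation}\label{series}
|w|+|dw|+|\partial_\xi w|\le C_\Lambda\sup|w(-2)|\quad\text{on }M\times[-1,0].
\end{equation}
Denote this solution by $w[h]$, and its value at time $0$ by $\hat h=\hat h(\xi,p)$.

Any function $z$ satisfies $\Box|z|^2\le2|z||\Box_\xi z|+C_\Lambda|z|^2$. If $z$ is bounded, Lemma \ref{mp}(iii) gives
\begin{equation}\label{girsanov}
|z(r_2)|^2\le C_\Lambda\Big(P_{r_2,r_1}|z(r_1)|^2+\int_{r_1}^{r_2}P_{r_2,r}\big(|z||\Box_\xi z|\big)\,dr\Big).
\end{equation}
The same argument for the negative part of $w[h]$ shows that $h\ge0$ implies $w[h]\ge0$. Also $\hat1=1$, and \eqref{girsanov} contains the estimate
\begin{equation}\label{hat}
|\hat h|^2\le C_\Lambda\,P_{0,-1}\Big|\int_{-3}^{-2}P_{-1,r}h\,dr\Big|^2 .
\end{equation}
For $g\ge0$ let $\cK(g)$ be the supremum of $\int_{-3}^{r'}P_{r',r}g\,dr$ over $M\times[-3,0]$.

\begin{lemma}\label{commute}
Let $h$ be smooth with compact support in $M\times[-3,-2]$, and suppose $\cK(|h|+|\partial h|)\le B$. Then, with $C'$ depending only on $n$, $B$ and $\Lambda$,
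\[
|d\hat h|\le C',\qquad|D\hat h-\widehat{Dh}|+|\partial_\xi\hat h-\widehat{Dh}|\le C'\cE^{1/8}.
\]
\end{lemma}

\begin{proof}
Put $w=w[h]$. Both $w$ and $w[Dh]$ are bounded by $B$, and \eqref{series} bounds $dw$ and $\partial_\xi w$ on $[-1,0]$. On $[-3,-1]$, formula \eqref{bochner} and Kato's inequality give $\Box(1+|\partial w|^2)^{1/2}\le|\partial h|$, so $|\partial w|\le1+B$. Using \eqref{bochner} again, on all of $[-3,0]$ we have
\[
\Box|\partial w|^2\le-\tfrac12|\nabla\partial w|^2+C'\big(1+|\partial h|+|\nabla\partial b|^2\big).
\]
By Lemma \ref{mp} and \eqref{split}, it follows that $\cK(|\nabla\partial w|^2)\le C'$.

Let $z=Dw-w[Dh]$, so that $|z|\le C'$. By \eqref{bochner}, $\Box Dw-D\Box w=-\langle\nabla\partial w,\nabla\partial b\rangle$. Also $|[D,\ov D]w|\le C|\nabla\partial b||dw|$. Hence
\[
|\Box_\xi z|\le C'|\nabla\partial b|\,(1+|\nabla\partial w|).
\]
Now \eqref{girsanov}, \eqref{split} and the Cauchy-Schwarz inequality give $|z|^2\le C'\cE^{1/2}$ on $M\times[-3,0]$. Finally, $z'=\partial_\xi w-(r+1)w[Dh]$ vanishes at $r=-1$ and satisfies $|z'|\le C'$ and $\Box_\xi z'=z$ on $[-1,0]$. By \eqref{girsanov}, \eqref{split} and Jensen's inequality, $|z'|^2\le C'\cE^{1/4}$.
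\end{proof}

\begin{proof}[Proof of Theorem \ref{left}]
We use two cut-off functions. The first is $\Phi=e^{-v/m}$. By \eqref{resc},
\begin{equation}\label{Phi}
\Box(1-\Phi)\ge\frac\Phi m\tr_\omega\omega_T+\frac{|\nabla\Phi|^2}\Phi,\qquad|\ddbar\Phi|\le n+4|\Ric|+\Box(1-\Phi).
\end{equation}
For the second, let $\phi(S)=\exp(-3S/(1-S))$ for $0\le S<1$ and $\phi(S)=0$ for $S\ge1$. This function satisfies $\phi\le-\phi'$, $(\phi')^2\le3\phi''$ and $1-\phi\le3S$. Put
\[
\zeta=\phi\big(\delta(R+1)+\delta'\Psi\big),
\]
where $\delta'>0$ is so small that $\delta'\Psi(0)\le\delta$ on $\gamma$. Then $\zeta$ has compact support and
\begin{equation}\label{zeta}
\Box(1-\zeta)\ge\delta\zeta|\Ric|^2+\tfrac13|\nabla\zeta|^2 .
\end{equation}
From Lemma \ref{mp}(ii) and \eqref{resc} we obtain
\begin{equation}\label{small}
\begin{gathered}
\int_{-3}^{-2}P_{-1,r}|\nabla\Phi|^2\,dr\le1-\Phi(-1),\qquad\int_{-3}^{-2}P_{-1,r}|\nabla\zeta|^2\,dr\le3\big(1-\zeta(-1)\big)\quad\text{on }M,\\
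P_{0,r}(1-\Phi)\le C/m,\qquad P_{0,r}(1-\zeta)\le C\delta\quad\text{on }\gamma,\text{ for }r\le-1 .
\end{gathered}
\end{equation}
Consider on $M\times[-3,-2]$ the three functions
\[
h_1=\zeta\Phi u,\qquad h_2=\zeta\Phi,\qquad h_3=\zeta\,\ov D\Phi .
\]
We have $|\nabla u|^2\le\tr_\omega\omega_T$ and $|\partial h_3|\le\zeta|\ddbar\Phi|+|\nabla\Phi|(|\nabla\zeta|+|\nabla\partial b|)$. Each of $\Box(1-\Phi)$, $\Box(1-\zeta)$ and $|\nabla\partial b|^2$ has $\cK\le1$. By \eqref{Phi} and \eqref{zeta}, Lemma \ref{commute} therefore applies to $h_1,h_2,h_3$ with $B$ independent of $\tau$. By Lemma \ref{arc}, the errors in that lemma have average $o(1)$ along $\gamma$, uniformly in $\xi$.

First consider $h_1$. Assume $m\ge A^2$ and $\delta\le1/m$. For $p\in\gamma$, apply \eqref{hat} to $h_1-u_0(p)$ and use \eqref{var} and \eqref{small}. This gives $|\hat h_1-u_0|\le C_\Lambda$ on $\gamma$. So if $A$ is large in terms of $\Lambda$, then $\av_\gamma d\hat h_1(\gamma')\ge1+\kappa$. Since $d\hat h_1(\nabla b)=\re D\hat h_1$, Lemmas \ref{arc} and \ref{commute} yield
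\begin{equation}\label{stretch}
\av_\gamma\re\widehat{Dh_1}\ge1+\kappa-o(1)\qquad\text{for all }|\xi|\le\Lambda .
\end{equation}

Next, \eqref{resc} gives $m\ddbar\Phi\ge\Phi\,(\omega_T-\omega+(T'-r)\Ric)$. Evaluate this on $(V,\ov V)$, using $\omega(V,\ov V)\le1$ and $\omega_T(V,\ov V)\ge|Du|^2\ge2\re Du-1$. We find
\begin{equation}\label{key}
\begin{aligned}
m\re Dh_3\ \ge\ &2\re Dh_1-2+(T'-r)\zeta\Phi\Ric(V,\ov V)\\
&-CA\big(|\nabla\zeta|+\zeta|\nabla\Phi|\big)-m|\nabla\Phi|\big(|\nabla\zeta|+\zeta|\nabla\partial b|\big).
\end{aligned}
\end{equation}
In a unitary frame, $\Ric(V,\ov V)=(\nabla_{\bar k}\nabla_kb_i-\nabla_i\Delta b)\,b_{\bar i}$. Integrate by parts against $\zeta\Phi\,d\nu_r$, where $\nu_r=\nu_{q,-1;r}$ and $q\in M$. By Lemma \ref{fisher}, \eqref{split} and \eqref{small},
\begin{align*}
\Big|\int_{-3}^{-2}&\!\int(T'-r)\zeta\Phi\Ric(V,\ov V)\,d\nu_r\,dr\Big|\\
&\le C\int_{-3}^{-2}\!\int|\nabla\partial b|\big(|\nabla\partial b|+|\nabla\zeta|+|\nabla\Phi|+|\nabla\log K|\big)\,d\nu_r\,dr\le C\,\cE(q,-1)^{1/2}.
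\end{align*}
By \eqref{hat} and \eqref{split}, the image of the Ricci term under $h\mapsto\hat h$ is thus bounded by $C_\Lambda\cE^{1/2}$. By \eqref{hat}, \eqref{split} and \eqref{small}, the image of the second line of \eqref{key} is bounded on $\gamma$ by $C_\Lambda(Am^{-1/2}+m\delta^{1/2}+m\cE^{1/2})$.

Define two functions on the disk $|\xi|\le\Lambda$ by
\[
H=m\av_\gamma(1-\hat h_2),\qquad F=m\av_\gamma\hat h_3 .
\]
Then $H\ge0$, and \eqref{small} gives $H(0)\le C_2$, with $C_2$ independent of all the parameters. By \eqref{stretch}, \eqref{key} and Lemma \ref{commute},
\[
\re\partial_\xi F\ge2\kappa-C_\Lambda\big(Am^{-1/2}+m\delta^{1/2}\big)-o(1).
\]
Since $h_2$ is real and $|\ov Dh_2-h_3|\le|\nabla\zeta|$, we also have
\[
|\partial_{\bar\xi}H+F|\le C_\Lambda m\delta^{1/2}+o(1).
\]
Choose $\Lambda$ with $\kappa\Lambda^2>C_2+2$. Then choose $A$, $m$, $\delta$ and $\tau$ in turn, so that $\re\partial_\xi F\ge\kappa$ and $|\partial_{\bar\xi}H+F|\le1/\Lambda$ on the disk. Viewed as a plane vector field, $F$ has divergence $2\re\partial_\xi F$, and the gradient of $H$ is $2\partial_{\bar\xi}H$. By the divergence theorem, the mean $\mathcal H(\varrho)$ of $H$ over the circle $|\xi|=\varrho$ satisfies $\mathcal H'(\varrho)\le-2\kappa\varrho+2/\Lambda$. Hence
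\[
0\le\mathcal H(\Lambda)\le C_2-\kappa\Lambda^2+2<0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of part (iv) of Theorem \ref{main} when $\dim Y_N=n$]
By Lemma \ref{right} and Theorem \ref{left}, $d_t(x,y)$ is continuous in $t$ for $x,y\in M$. The family $d_t$, $t\in[t_0,T]$, is equicontinuous on $W\times W$, so it is jointly continuous. The surjections of $W$ onto $Z_s$ and $Z_t$ define a correspondence between these spaces. Their Gromov-Hausdorff distance is therefore at most $\frac12\sup_{W\times W}|d_s-d_t|$.
\end{proof}

\section{The collapsing time}\label{seccollapse}

In this section $\dim Y_N<n$. Define $\theta_t$, $\Omega(t)$, $\varphi$ and $\varphi^\lambda$ as before. By truncation, the preceding results hold for times less than $T$. We prove part (iii) of Theorem \ref{main}, which also completes part (iv).

\begin{lemma}\label{unif}
As $t\to T$, each $\varphi^\lambda(t)$ converges uniformly to the pull-back of a continuous function on $Y_N$.
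\end{lemma}

\begin{proof}
We drop $\lambda$ from the notation. Near $T$ we have $\dot\varphi\le C$ and $\ddot\varphi\le C$. Take $a$ near $T$ and put $\tau=T-a$. The function $F_a=2\varphi(a+\tau/2)-\varphi(a)$ is continuous on $W$, and
\begin{equation}\label{Fa}
F_a\le\varphi(a)+\tau\dot\varphi(a)+C\tau^2\quad\text{on }M .
\end{equation}
Suppose that $\phi$ is continuous and $\theta_T$-plurisubharmonic, with $\phi\le\varphi(a)+\tau\dot\varphi(a)$. Put
\[
w=\frac{T-t}\tau\,\varphi(a)+\frac{t-a}\tau\,\phi+n\int_a^t\log\frac{T-r}\tau\,dr,\qquad\omega'=\frac{T-t}\tau\,\omega(a).
\]
Then $\theta_t+\ddbar w\ge\omega'$ and $\dot w\le\log((\omega')^n/\Omega_N)$. So $\Box(w-\varphi)\le0$ in the viscosity sense, and Lemma \ref{mp}(i) gives
\begin{equation}\label{lower}
\varphi(t)\ge\frac{T-t}\tau\,\varphi(a)+\frac{t-a}\tau\,\phi-n\tau\qquad(a\le t<T).
\end{equation}
By \eqref{Fa} we may take $\phi$ constant, so $\varphi$ is bounded. Since $\dot\varphi\le C$, it converges pointwise on $W$ to a bounded $\theta_T$-plurisubharmonic function $\varphi_T$. This function is pulled back from $Y_N$, because the fibers are connected. From $\ddot\varphi\le C$ we get $\varphi_T\le F_a+C\tau^2$.

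By the continuous approximation property proved in \cite{CC}, every $\omega_{Y_N}$-plurisubharmonic function is a decreasing limit of continuous ones. Let $\phi_j$ decrease to $\varphi_T$. By compactness, $\phi_j\le F_a+C\tau^2+\tau$ for large $j$. By \eqref{Fa} we may then use $\phi=\phi_j-C\tau$ in \eqref{lower}, and obtain $\varphi_T\ge\phi_j-C\tau$. As $\tau$ is arbitrary, $\phi_j\to\varphi_T$ uniformly. So $\varphi_T$ is continuous, and Dini's theorem applies to $\varphi(t)-Ct$.
\end{proof}

\begin{proof}[Proof of part (iii) of Theorem \ref{main}]
The constants $\lambda_0$ and $L$ of Proposition \ref{grad} do not depend on the final time. So by Lemma \ref{unif}, Corollary \ref{feller} holds up to time $T$. The constant of Proposition \ref{conc} is also uniform up to $T$. For fixed $s<T$, the measures $\nu_{x,t;s}$ with $t$ near $T$ are tight, by \eqref{tight} for one truncation and the semigroup property. Hence the proof of Proposition \ref{equi} applies when $t_j\to T^-$. In particular the $d_t$, $t\in[t_0,T)$, are equicontinuous and uniformly bounded on $W\times W$.

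Choose finitely many smooth functions $f_k$ separating the points of $Y_N$, and put $d_Y(p,q)=\sum_k|f_k(p)-f_k(q)|$. By the previous paragraph, for each $\ve>0$ there is $C_\ve$ such that
\begin{equation}\label{upper}
d_s\le\ve+C_\ve\,d_Y\quad\text{on }W\times W,\text{ for all $s$ close to }T .
\end{equation}

Put $S=\tr_\omega\theta_T$ and $F=(T-t)\dot\varphi+\varphi$. Near $T$ we have $\varphi_T-C\le F\le C$ and $\Box F=S-n$. The Chern-Lu inequality gives $\Box(\log(1+S)-AF)\le An$ for large $A$. By Lemma \ref{schwarz}, $S$ is bounded on $M\times[a,T']$ for $a$ near $T$ and each $T'<T$. So Lemma \ref{mp}(i) gives $S\le C$ up to time $T$, and thus $d_Y\le Cd_t$.

Combining this with \eqref{upper} and Proposition \ref{conc}, we get
\[
\int d_s(y,\cdot)\,d\nu_{y,t;s}\le\ve+C_\ve'\sqrt{t-s}.
\]
As in Lemma \ref{right}, it follows that $d_s\le d_t+3\ve$ whenever $s<t<T$ and $s$ is close to $T$. Hence $d_t$ converges pointwise, and by equicontinuity uniformly, to a continuous pseudometric $d_T$. By \eqref{upper} it descends to $Y_N$, and it separates points because $d_Y\le Cd_T$. Since $Y_N$ is compact, $d_T$ induces its topology. This completes the proof of Theorem \ref{main}.
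\end{proof}

\section{Application to projective manifolds}

\begin{proof}[Proof of Corollary \ref{proj}]
Let $T>0$ be such that $H+TK_X$ is pseudo-effective. By the existence of log terminal models and the finiteness of ample models \cite[Theorem 1.2 and Corollary 1.1.5]{BCHM}, there are times $0=T_0<\dots<T_N=T$ with the following properties. The ample model of $H+tK_X$ is a fixed variety $X_i$ for $t\in(T_{i-1},T_i)$. It maps with connected fibers onto the ample models $Y_{i-1}$ and $Y_i$ at the endpoints, and at each endpoint the transform of $H+tK_X$ is the pull-back of the corresponding ample divisor.

For $t<T$ the divisor $H+tK_X$ is big, so these models are birational to $X$, except possibly $Y_N$. The transform of $H+tK_X$ on $X_i$ is ample for an interval of values of $t$, so $K_{X_i}$ is $\mathbb Q$-Cartier. Moreover $X_i$ is klt, since it underlies the log canonical model of a klt pair $(X,B)$ with $B\sim_{\mathbb Q}H/t$, for rational $t\in(T_{i-1},T_i)$. We thus have a surgery sequence, and Theorem \ref{main} applies. Near $t=0$ the flow is smooth on $X$, so the path is continuous there as well.
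\end{proof}

\end{document}
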